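\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}

\title{Counting Homomorphic Cycles in Degenerate Graphs\\ Below the Combinatorial Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gishboliner, Levanzov, Shapira and Yuster showed that the homomorphisms of $C_{2k}$ and $C_{2k+1}$ into an $n$-vertex graph of bounded degeneracy can be counted in time $\tilde O(n^{d_k})$, where $d_k$ is the best known exponent for detecting directed $k$-cycles in sparse digraphs. For $k\ge 9$, even the recent bound $\omega\le 9/4$ leaves this exponent at $2-1/\lceil k/2\rceil$, the value attained by a combinatorial algorithm of Alon, Yuster and Zwick from 1997.

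We lower the exponent for every $k\ge 9$. More precisely, for each $k\ge5$ we find $\eps_k\ge 2^{-O(k)}$ for which the following hold.
\begin{itemize}
\item The homomorphisms of $C_{2k}$ and $C_{2k+1}$ into an $n$-vertex graph of bounded degeneracy can be counted in time $\tilde O(n^{2-1/\lceil k/2\rceil-\eps_k})$.
\item In any $m$-edge digraph, the closed walks of length $k$ can be counted, and a directed $k$-cycle can be detected, in time $\tilde O(m^{2-1/\lceil k/2\rceil-\eps_k})$.
\end{itemize}
Both results come from an algorithm for multiplying a sparse matrix by a dense one. For every $\eps>0$ there is $\delta>0$ such that an $n\times n$ matrix with $m$ non-zero entries can be multiplied by an arbitrary $n\times n$ matrix in time $O(n^{2+\eps}+mn^{1-\delta})$. All our algorithms are deterministic, and none relies on a bound for $\omega$.
\end{abstract}

\section{Introduction}

A basic question about sparse graphs is how quickly one can count the occurrences of a fixed small pattern. Counting homomorphisms is the core of this question, since the number of copies of a pattern is a linear combination of homomorphism counts \cite{CDM}. Cycles are the first patterns for which linear time appears to be out of reach, and the exponents known for long cycles go back to the 1990s. In this paper we improve them.

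\subsection{Detecting and Counting Cycles}

Let $k$ be fixed, and let $n$ and $m$ be the numbers of vertices and edges of the input. Alon, Yuster and Zwick \cite{AYZ} gave a combinatorial algorithm that detects a directed $k$-cycle in time $O(m^{2-1/\lceil k/2\rceil})$. Yuster and Zwick \cite{YZ} brought in fast matrix multiplication and obtained time $\tilde O(m^{c_k})$. The exponent $c_k$ is defined by a dynamic program, which was analyzed by Dalirrooyfard, Vuong and Vassilevska Williams \cite{DVW}. Following \cite{GLSY}, we write
\[
d_k=\min\{c_k,\ 2-1/\lceil k/2\rceil\}.
\]
The value of $c_k$ depends on the exponent $\omega$ of the matrix multiplication algorithm that is used. For long cycles, matrix multiplication does not help. The following fact is known for odd $k$ \cite{DVW}, and we verify it for all $k$ in the appendix.

\begin{observation}\label{obs:ck}
Let $k\ge3$. If $\omega\ge 2+1/(\lceil k/2\rceil-1)$, then $d_k=2-1/\lceil k/2\rceil$.
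\end{observation}

The best bound known at present is $\omega\le 9/4$ \cite{OpenAI}. Thus $2-1/\lceil k/2\rceil$ has remained the best known exponent for every $k\ge 9$.

\subsection{Counting Homomorphisms in Degenerate Graphs}

A graph is \emph{$\kappa$-degenerate} if its vertices can be ordered so that each has at most $\kappa$ neighbors later in the order. Write $\textsc{hom-cnt}_H$ for the problem of counting the homomorphisms from $H$ to an input graph. The study of such problems under bounded degeneracy began with Chiba and Nishizeki \cite{CN}, and Bressan \cite{Bressan} gave an algorithm for general $H$. Under a standard hypothesis, near-linear time is possible exactly when $H$ has no induced cycle of length at least $6$ \cite{BGLSS,BPS}.

For cycles, the main theorem of Gishboliner, Levanzov, Shapira and Yuster \cite[Theorem 1]{GLSY} solves $\textsc{hom-cnt}_{C_{2k}}$ and $\textsc{hom-cnt}_{C_{2k+1}}$ in bounded-degeneracy graphs in time $\tilde O(n^{d_k})$. They also proved that a smaller exponent would give a faster algorithm for directed $k$-cycle detection in general digraphs \cite[Theorem 2]{GLSY}. Paul-Pena and Seshadhri \cite{PS} later obtained the same exponents for counting copies of cycles of length at most $10$. To our knowledge, the exponents themselves have changed only through better bounds for matrix multiplication.

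\subsection{Our Results}

We show that the exponent $2-1/\lceil k/2\rceil$ can be beaten however large $k$ is.

\begin{theorem}[Main Result]\label{thm:main}
For every $k\ge5$ there is $\eps_k\ge 2^{-O(k)}$ such that $\textsc{hom-cnt}_{C_{2k}}$ and $\textsc{hom-cnt}_{C_{2k+1}}$ can be solved deterministically in bounded-degeneracy graphs in time
\[
\tilde O\big(n^{2-1/\lceil k/2\rceil-\eps_k}\big).
\]
In $\kappa$-degenerate graphs, the running time is at most $\kappa^{O(k)}$ times this bound.
\end{theorem}

By Observation \ref{obs:ck}, this is a polynomial improvement on \cite[Theorem 1]{GLSY} for all $k\ge9$, that is, for all cycles of length at least $18$. It will remain an improvement for all large $k$ after any further progress on matrix multiplication short of $\omega=2$.

In view of the reduction in \cite{GLSY}, Theorem \ref{thm:main} must come with progress on general digraphs. We prove the following statement, in which $\eps_k$ is the same constant. Taking all the $M_i$ to be one adjacency matrix, it counts closed walks of length $k$.

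\begin{theorem}\label{thm:trace}
Let $k\ge5$. Given $m\times m$ integer matrices $M_1,\dots,M_k$ with at most $m$ non-zero entries each, one can compute $\tr(M_1\cdots M_k)$ deterministically in time $\tilde O(m^{2-1/\lceil k/2\rceil-\eps_k})$.
\end{theorem}

\begin{corollary}\label{cor:detect}
For every $k\ge5$, the following can be done deterministically.\\
(i) Detecting a directed $k$-cycle in an $m$-edge digraph in time $\tilde O(m^{2-1/\lceil k/2\rceil-\eps_k})$.\\
(ii) Detecting a (directed) cycle of length $2k$, or one of length $2k+1$, in an $n$-vertex (di)graph of bounded degeneracy in time $\tilde O(n^{2-1/\lceil k/2\rceil-\eps_k})$.
\end{corollary}

For $k\ge 9$, part (i) improves on \cite{AYZ,DVW,YZ}, and part (ii) improves on \cite[Theorem 4]{GLSY}.

The difficult inputs for the earlier algorithms are roughly regular, with $m\approx n^{1+1/(\lceil k/2\rceil-1)}$. On these inputs the bottleneck is the product of a sparse matrix and a dense one. This takes time $O(mn)$ by the direct method, and fast matrix multiplication is slower when $m<n^{\omega-1}$. Our main tool gives a polynomial speedup as soon as $m$ is polynomially larger than $n$. We write $\nnz(A)$ for the number of non-zero entries of $A$.

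\begin{theorem}\label{thm:spmm}
For every $0<\eps\le1$ there is $\delta\ge 2^{-O(1/\eps)}$ such that the product $AB$ of two $n\times n$ integer matrices can be computed deterministically in time
\[
O\big(n^{2+\eps}+\nnz(A)\cdot n^{1-\delta}\big).
\]
\end{theorem}

Here is an outline of the proof. For a suitable constant $N$, we carry out $s\ge N^{1-\eps}$ independent $N\times N$ matrix products with the \emph{same} $N^3$ multiplications, so that each product costs at most $N^{2+\eps}$ of them. The products interfere with one another, and the answers are wrong. However, the error in each output entry is a bilinear form whose rank is only a small fraction of $N$. After the identity is transposed, this says that each entry of $A$ takes part in few correcting multiplications. We apply the identity recursively and stop a branch once it has passed through many corrections. The branches that continue are few, and those that stop contain few non-zero entries of $A$.

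The low rank comes from convexity. Each product is stored in its own set of characters of an abelian group, and is read off by summing over the cosets of its own subgroup. On these cosets its own characters have frequency vectors of typical Euclidean length. Almost all characters of the other products have shorter frequency vectors, and in high dimension there are few short vectors.

\paragraph{What is not proved.}
The saving $\eps_k$ is extremely small, and the hidden constants are enormous. For $k\le8$ we claim no improvement on $d_k$. The result one would most like is an exponent $2-\eps$ with $\eps>0$ independent of $k$, which would refute the $k$-cycle hypothesis of \cite{AHRVW}. We neither prove nor disprove this. Theorem \ref{thm:spmm} alone cannot give it, since its output already has size $n^2$.

\subsection{Related Work}

The closest algorithmic work is that of Alman and Vassilevska Williams \cite{AV}. They compute a sparse set of prescribed entries of an $N\times D$ by $D\times N$ product in truly subquadratic time, for $D\le N^{0.12}$. The idea of exploiting one sparse matrix by pruning a recursive bilinear algorithm is theirs. Karingula and Lovett \cite{KL} simplified their proof in terms of shared and private products, and we borrow this terminology. Majdoddin \cite{Majdoddin} extended the range to $D\le N^{0.172}$. Cutting a square product into products that are this thin costs far more than $n^{2+\eps}$, so we need a different identity. A recent preprint \cite{Beyond} extends the range beyond the dual exponent of matrix multiplication. We have seen only an excerpt of it, so we cannot exclude an overlap with Theorem \ref{thm:spmm}. None of its results is used here.

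Several other ingredients have earlier sources. Computing several matrix products with the same multiplications and then correcting them goes back to Pan \cite{Pan} and Sch\"onhage \cite{Schonhage}. Placing many products in one abelian group algebra is due to Cohn, Kleinberg, Szegedy and Umans \cite{CKSU}. Splitting a recursion according to the number of correction steps is close to an argument of Alman, Li, Pant, Pratt and Williams \cite{ALPPW} for hypercliques. Our use of convexity and concentration follows the spirit of Salem and Spencer \cite{SS}, Behrend \cite{Behrend}, and Alon, Moitra and Sudakov \cite{AMS}.

As for lower bounds, a reduction of Lincoln, Vassilevska Williams and Williams \cite{LVW} shows that the exponent $2-1/\lceil k/2\rceil$ is conditionally optimal for combinatorial algorithms. Our algorithms are algebraic, so there is no conflict.

\paragraph{Paper Overview:}
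Section \ref{sec:prelim} fixes conventions. Section \ref{sec:reduction} reduces homomorphism counting to traces of sparse products. Section \ref{sec:trace} derives Theorems \ref{thm:trace} and \ref{thm:main} from Theorem \ref{thm:spmm}. Theorem \ref{thm:spmm} is proved in Sections \ref{sec:recursion} and \ref{sec:identity}, which contain the recursion and the underlying identity, respectively. Section \ref{sec:detect} proves Corollary \ref{cor:detect}.

\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with words of logarithmic length. The entries of all integer input matrices are polynomially bounded in the dimension, and sparse matrices are given as lists of their non-zero entries. Constants in running times may depend on $k$ and $\eps$. The constants in $2^{-O(k)}$, $2^{\pm O(1/\eps)}$ and $\kappa^{O(k)}$ are absolute. We write $\|\cdot\|$ for the Euclidean norm. If $A$ is the adjacency matrix of $G$, then the number of homomorphisms from $C_L$ to $G$ is $\tr(A^L)$.

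Our algorithm for Theorem \ref{thm:spmm} is built from the following kind of identity.

\begin{definition}\label{def:scheme}
Let $A^1,\dots,A^s$ and $B^1,\dots,B^s$ be $N\times N$ matrices of distinct variables. An \emph{$(N,s,\theta)$-scheme} over a field $\K$ is a finite list of \emph{multiplications} $\alpha\cdot\beta$. In each of them, the left factor $\alpha$ is a sum of distinct entries of the $A^a$, and the right factor $\beta$ is a linear form in the entries of the $B^a$. Every entry of every product $A^aB^a$ is required to be a $\K$-linear combination of the multiplications. Moreover, the list consists of two parts.
\begin{enumerate}
\item There are $N^3$ \emph{shared} multiplications. Each entry of each $A^a$ appears in the left factors of exactly $N$ of them.
\item The other multiplications are \emph{private}, and their left factors are single entries. Each entry of each $A^a$ is the left factor of at most $\theta N$ of them.
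\end{enumerate}
\end{definition}

The identities of a scheme are bilinear, with the entries of the $A^a$ always on the left. Hence they remain valid when the variables are replaced by square blocks of equal size.

\section{Homomorphism Counting and Sparse Matrix Products}\label{sec:reduction}

The following reduction is, in substance, the one in \cite{GLSY,PS}. We include a short proof in matrix form.

\begin{lemma}\label{lem:reduction}
Let $L\in\{2k,2k+1\}$ and $\kappa\ge1$, and let $G$ be a $\kappa$-degenerate graph on $n$ vertices. Let $A_1,\dots,A_L$ be $0/1$ matrices indexed by $V(G)$, whose non-zero entries all correspond to edges of $G$. In time $\tilde O(\kappa^Ln)$ one can write $\tr(A_1\cdots A_L)$ as a sum of at most $2^L$ terms $\tr(M_1\cdots M_k)$, where each $M_i$ is an $n\times n$ integer matrix with $\nnz(M_i)\le\kappa^Ln$.
\end{lemma}

\begin{proof}
Index the matrices in a degeneracy order, which can be found in linear time \cite{MB}. Write $A_i=U_i+D_i$, with $U_i$ strictly upper triangular and $D_i$ strictly lower triangular. Then $U_i$ has at most $\kappa$ ones in each row, and $D_i$ has at most $\kappa$ ones in each column.

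Expand $A_1\cdots A_L$ into $2^L$ words. The word with only $U$'s and the word with only $D$'s have trace zero. Any other word can be rotated, without changing its trace, so that it begins with a $D$ and ends with a $U$. It then splits into at most $\lfloor L/2\rfloor=k$ segments, each consisting of $a\ge1$ factors of type $D$ followed by $b\ge1$ factors of type $U$.

Write the product of such a segment as $DU$. Each column of $D$ has at most $\kappa^a$ non-zero entries, and each row of $U$ has at most $\kappa^b$. These can be listed by following walks from the corresponding vertex. The matrix $DU$ is the sum, over all vertices $z$, of column $z$ of $D$ times row $z$ of $U$. So it has at most $\kappa^{a+b}n$ non-zero entries and can be computed in time $\tilde O(\kappa^{a+b}n)$. If there are fewer than $k$ segments, append identity matrices.
\end{proof}

\section{Counting Homomorphisms of Cycles: Using Sparse-by-Dense Products}\label{sec:trace}

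In this section we assume Theorem \ref{thm:spmm}. As in \cite{AYZ}, we classify vertices by degree. The new point is that the combinatorial methods already give a saving, except along stretches of the cycle on which every degree is close to $m^{1/\lceil k/2\rceil}$. There Theorem \ref{thm:spmm} applies.

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Put $\ell=\lceil k/2\rceil\ge3$. By appending an identity matrix if necessary, we may assume that $k=2\ell$. We call the elements of $\Z_{2\ell}$ \emph{positions}. Let $\delta\le1$ be given by Theorem \ref{thm:spmm} for $\eps=1/(2\ell)$, and set
\[
\gamma=\frac{\delta}{8\ell^2}\ge 2^{-O(k)},\qquad T=m^{2-1/\ell-\gamma}.
\]
We give an algorithm with running time $\tilde O(T)$, so that we can take $\eps_k=\gamma$.

For a position $i$ and an index $v$, let $\deg_i(v)$ be the number of non-zero entries in column $v$ of $M_{i-1}$ plus the number in row $v$ of $M_i$. Then $\sum_v\deg_i(v)\le2m$. At position $i$, call $v$
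\[
\text{\emph{high} if }\deg_i(v)>m^{1/\ell+\gamma},\qquad \text{\emph{low} if }\deg_i(v)\le m^{1/\ell-\ell\gamma},
\]
and \emph{medium} otherwise. Choose one of the three classes $V_i$ at each position $i$, and restrict $M_i$ to the rows $V_i$ and the columns $V_{i+1}$. The required trace is the sum of the traces obtained from the $3^{2\ell}$ choices. So we fix one choice, keep the name $M_i$ for the restricted matrices, and call a position high, medium or low according to its class.

Suppose first that some position $i$ is high. Then $|V_i|\le2m^{1-1/\ell-\gamma}$. For each $v\in V_i$, multiply the unit row vector of $v$ by $M_i,M_{i+1},\dots,M_{i-1}$ in turn, and read off coordinate $v$. This takes time $O(m)$ for each $v$, and the results add up to the trace. The total time is $O(T)$.

From now on no position is high. Let $P_i=M_iM_{i+1}\cdots M_{i+\ell-1}$. We claim that the non-zero entries of $P_i$ can be listed in time $\tilde O(T)$ in each of the following two situations.

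\smallskip\noindent\emph{(a) One of the positions $i+1,\dots,i+\ell-1$ is low.}
Enumerate the walks that contribute to $P_i$, starting from a non-zero entry of $M_i$ and extending one step at a time. Their number is at most
\[
m\cdot\big(m^{1/\ell+\gamma}\big)^{\ell-2}\cdot m^{1/\ell-\ell\gamma}=m^{2-1/\ell-2\gamma}\le T.
\]
Every factor here is at least $1$, so the same bound holds for the partial walks of each length. Sorting the walks by their endpoints and adding up their weights gives $P_i$.

\smallskip\noindent\emph{(b) All the positions $i,\dots,i+\ell$ are medium.}
Each of the corresponding classes has size at most $n_0=\lceil 2m^{1-1/\ell+\ell\gamma}\rceil$. Regard the factors of $P_i$ as $n_0\times n_0$ matrices, and multiply them from right to left using Theorem \ref{thm:spmm}. The left operand always has at most $m$ non-zero entries, so the time is $O(n_0^{2+1/(2\ell)}+mn_0^{1-\delta})$. By the choice of $\gamma$, the exponents of $m$ in these two terms satisfy
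\begin{align*}
\Big(1-\frac1\ell+\ell\gamma\Big)\Big(2+\frac1{2\ell}\Big)&\le 2-\frac{3}{2\ell}+3\ell\gamma\le2-\frac1\ell-\gamma,\\
1+\Big(1-\frac1\ell+\ell\gamma\Big)(1-\delta)&\le2-\frac1\ell+\ell\gamma-\frac\delta2\le2-\frac1\ell-\gamma .
\end{align*}
So the time is $O(T)$, and the claim is proved.

\smallskip
The trace that we want equals $\tr(P_iP_{i+\ell})=\sum_{x,y}P_i[x,y]P_{i+\ell}[y,x]$, for any $i$. Given the two lists of non-zero entries, it can be computed by sorting. It remains to find $i$ such that each of $P_i$ and $P_{i+\ell}$ falls under (a) or (b).

If no position is low, then any $i$ will do, by (b). If there are two low positions $j$ and $j+c$ with $2\le c\le\ell$, take $i=j+1$. Then (a) applies to $P_i$ because of position $j+c$, and to $P_{i+\ell}$ because of position $j$. Otherwise there is a low position $j$ such that all low positions lie in $\{j,j+1\}$. Take $i=j-1$. Then (a) applies to $P_i$. Since $\ell\ge3$, the positions $i+\ell,\dots,i+2\ell$ avoid $j$ and $j+1$, so (b) applies to $P_{i+\ell}$.
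\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L\in\{2k,2k+1\}$. Apply Lemma \ref{lem:reduction} with every $A_i$ equal to the adjacency matrix of the input graph. Evaluate each of the resulting traces by Theorem \ref{thm:trace}, with $m=\kappa^Ln$ and with the matrices padded by zeros.
\end{proof}

\section{Sparse-by-Dense Products: The Recursion}\label{sec:recursion}

Here we deduce Theorem \ref{thm:spmm} from the following lemma, which is proved in the next section.

\begin{lemma}\label{lem:scheme}
For all $0<\eps,\theta\le1$ there is an $(N,s,\theta)$-scheme over a cyclotomic field $\mathbb Q(\zeta)$ with
\[
s\ge N^{1-\eps},\qquad N\ge4^{1/\eps},\qquad \log_2N\le 2^{O(1/\eps)}/\theta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:spmm}]
We obtain the running time $O(n^{2+3\eps}+\nnz(A)\,n^{1-\delta})$. The theorem follows on replacing $\eps$ by $\eps/3$.

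Fix the scheme of Lemma \ref{lem:scheme} for $\theta=\eps/6$. It depends only on $\eps$, so it can be built into the algorithm. By padding with zeros we may assume that $n=N^t$ with $t\ge1$. Put $p=\lceil\eps t\rceil\le t$.

A \emph{batch} is a list of $s$ pairs of square matrices of the same order, all stored densely. The following procedure receives a batch and a counter $c$, and returns the $s$ products.
\begin{enumerate}
\item If $c=p$, or if the matrices have order $1$, multiply each pair directly. That is, for each non-zero entry of the left matrix, add a multiple of a row of the right matrix to a row of the result.
\item Otherwise, view all the matrices as $N\times N$ block matrices, and form the two factors of every multiplication of the scheme. Group the shared multiplications into batches, and process them recursively with counter $c$. Group the private multiplications into batches, and process them recursively with counter $c+1$. Incomplete batches are filled with zero matrices. Combine the results as the scheme prescribes.
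\end{enumerate}
We call the procedure with $c=0$ on the batch formed by $(A,B)$ and $s-1$ pairs of zero matrices. Correctness is immediate from Definition \ref{def:scheme}.

To each call at depth $u$ we attach a word of length $u$ in the letters $\mathsf S$ and $\mathsf P$, recording which steps on the way to it were shared and which were private. The counter of the call is the number of $\mathsf P$'s, and its matrices have order $n/N^u$. The call performs $O((n/N^u)^2)$ operations of its own, apart from the row operations in Step 1. We bound these two contributions separately.

\smallskip\noindent\emph{Operations other than row operations.}
A call has at most $\lceil N^3/s\rceil\le2N^{2+\eps}$ shared children. There are at most $sN^2\cdot\theta N\le sN^3$ private multiplications, so it has at most $N^3$ private children. Hence the calls that have a given word, of length $u$ and with $c\le p$ letters $\mathsf P$, contribute at most a constant times
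\[
(2N^{2+\eps})^{u-c}\,N^{3c}\,\frac{n^2}{N^{2u}}\le 2^uN^{\eps u}N^c\,n^2\le 2^t\,N\,n^{2+2\eps}.
\]
There are fewer than $2^{t+1}$ words, and $4^t\le n^\eps$ because $N\ge4^{1/\eps}$. The total is therefore $O(n^{2+3\eps})$. This bound also covers Step 1 for matrices of order $1$.

\smallskip\noindent\emph{Row operations in calls with $c=p$.}
Define the \emph{load} of a call to be the total number of non-zero entries in its left matrices. Consider a call with load $w$. Every left matrix of a child is a sum of blocks of the left matrices of this call. By Definition \ref{def:scheme}, the shared children have total load at most $Nw$, and the private children have total load at most $\theta Nw$.

Consequently, the calls that have a given word, of length $u$ and with $p$ letters $\mathsf P$, have total load at most $N^u\theta^p\nnz(A)$. A row operation in these calls costs $O(n/N^u)$, so together they contribute $O(\theta^p\,n\nnz(A))$. Such a word ends with its $p$-th letter $\mathsf P$ and has length at most $t$, so there are at most $\binom tp$ such words. Finally,
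\[
\binom tp\theta^p\le\Big(\frac{et\theta}{p}\Big)^p\le\Big(\frac e6\Big)^p\le2^{-\eps t}=n^{-\delta},
\qquad\text{where }\ \delta=\frac{\eps}{\log_2N}\ge2^{-O(1/\eps)} .
\]

It remains to check the cost of arithmetic. By scaling the right factors of the scheme, we may assume that their coefficients lie in $\Z[\zeta]$. The coefficients of the output combinations then lie in $\frac1D\Z[\zeta]$ for a fixed integer $D$. So every call receives and returns matrices over $\Z[\zeta]$, and its divisions by $D$ are exact. An element of $\Z[\zeta]$ is represented by a constant number of integers. The entries of the operands grow by at most a constant factor at each of the $O(\log n)$ levels, so all the integers that occur are polynomially bounded. Each operation thus takes constant time.
\end{proof}

\section{Sparse-by-Dense Products: The Identity}\label{sec:identity}

In this section we prove Lemma \ref{lem:scheme}. We first construct many partitions of one set, each with its own family of functions. On every part of a partition, its own functions are orthogonal, while the functions of all the other partitions together span a space of small dimension.

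\begin{lemma}\label{lem:code}
For all $0<\eps,\eta\le1$ there are integers $h$, $N=h^2$ and $s$ with
\[
s\ge N^{1-\eps},\qquad N\ge4^{1/\eps},\qquad \log_2N\le2^{O(1/\eps)}/\eta,
\]
a root of unity $\zeta$, a set $V$ of size $Nh$, and sets $\cT\subseteq\cY$ with $|\cY|=h$ and $|\cT|\ge(1-\eta)h$, such that the following holds. For each $a\in[s]$ there are a partition of $V$ into parts $V_{a,1},\dots,V_{a,N}$ of size $h$, and functions $f_{a,y}:V\to\mathbb Q(\zeta)\setminus\{0\}$ for $y\in\cY$. For all $a\in[s]$ and $j\in[N]$, they have the following two properties.
\begin{enumerate}
\item For $y,y'\in\cY$, the sum $\sum_{v\in V_{a,j}}f_{a,y}(v)/f_{a,y'}(v)$ equals $h$ if $y=y'$, and $0$ otherwise.
\item The restrictions to $V_{a,j}$ of the functions $f_{a',y}$ with $a'\ne a$ and $y\in\cT$ span a space $U_{a,j}$ of dimension at most $\eta h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=6b+1$ be the least integer of this form with $q\ge200^{1/\eps}$, and let $\zeta$ be a primitive $q$-th root of unity. Put
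\[
r=\lceil q^4/\eta\rceil,\qquad h=q^r,\qquad N=h^2,\qquad s=\lceil N/200^{2r}\rceil .
\]
Since $200\le q^\eps$, we have $N^{1-\eps}\le s\le2N/200^{2r}$. The two bounds on $N$ are immediate. For later use, note that $q\le r^{1/4}$, $\eta\ge 1/r$ and $r\ge200^4$.

\smallskip\noindent\emph{Typical vectors and short vectors.}
Let $I=\{-3b,\dots,3b\}$ and $\cY=I^r$, and let $\mu$ be the average of $x^2$ over $x\in I$. For a uniformly random $y\in\cY$, the quantity $\|y\|^2$ is a sum of $r$ independent variables with values in $[0,q^2]$. By Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\Pr\Big[\,\big|\|y\|^2-\mu r\big|\ge r\,\Big]\le\frac{q^4}{4r}\le\frac\eta4 .
\end{equation}
Call $y\in\cY$ \emph{short} if $\|y\|^2\le\mu r-r$. By \eqref{eq:cheb}, there are at most $\eta h/4$ short vectors.

The symmetric group $S_r$ acts on vectors by permuting their coordinates. Let $\cT$ be the set of all $y\in\cY$ such that $\|y\|^2\le\mu r+r$ and the orbit of $y$ has size at least $h/2^r$. There are at most $(r+1)^q$ orbits in $\cY$. So at most $(r+1)^q2^{-r}h\le h/(2r)\le\eta h/2$ vectors lie in orbits of size less than $h/2^r$. Together with \eqref{eq:cheb}, this gives $|\cT|\ge(1-\eta)h$.

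\smallskip\noindent\emph{Partitions and functions.}
For $x\in I$ and $i\in\{1,2,3\}$, put $t_i(x)=\lfloor(x+i-1)/3\rfloor$. These three integers lie in $[-b,b]$, differ from one another by at most $1$, and satisfy
\[
t_1(x)+t_2(x)+t_3(x)=x,\qquad |3t_i(x)-x|\le2 .
\]
We apply $t_i$ to vectors coordinatewise. It then commutes with the action of $S_r$.

Let $V=(\Z_q^r)^3$, which has size $h^3=Nh$. A \emph{frame} is a triple $\sigma=(\sigma_1,\sigma_2,\sigma_3)\in S_r^3$. The partition associated with $\sigma$ consists of the $N$ cosets of the subgroup
\[
H_\sigma=\{(\sigma_1x,\sigma_2x,\sigma_3x):x\in\Z_q^r\}.
\]
The functions associated with $\sigma$ are the characters
\[
f_{\sigma,y}(v_1,v_2,v_3)=\zeta^{\sum_{i=1}^3\langle\sigma_it_i(y),\,v_i\rangle}\qquad(y\in\cY).
\]
For two frames $\sigma,\sigma'$ and any $v\in V$, we have
\begin{equation}\label{eq:restrict}
f_{\sigma',y}\big(v+(\sigma_1x,\sigma_2x,\sigma_3x)\big)=f_{\sigma',y}(v)\,\zeta^{\langle z,x\rangle},
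\qquad z=z(\sigma,\sigma',y):=\sum_{i=1}^3t_i(\sigma_i^{-1}\sigma'_iy)\in\cY .
\end{equation}
Thus, on each coset of $H_\sigma$, the function $f_{\sigma',y}$ is determined up to a scalar by $z(\sigma,\sigma',y)$. We have $z(\sigma,\sigma,y)=y$, and distinct elements of $\cY$ are distinct modulo $q$. So Item 1 holds for every frame, by orthogonality of characters.

\smallskip\noindent\emph{Other frames give short vectors.}
Fix a frame $\sigma$ and a vector $y\in\cT$, and let $\sigma'$ be a uniformly random frame. We claim that
\begin{equation}\label{eq:short}
\Pr\big[z(\sigma,\sigma',y)\text{ is not short}\big]\le120^{2r}/N .
\end{equation}
Put $y_i=\sigma_i^{-1}\sigma_i'y$ and $u_i=t_i(y_i)$, so that $z=u_1+u_2+u_3$. The vectors $y_1,y_2,y_3$ are independent and uniform in the orbit of $y$. We use the identity
\[
\|u_1+u_2+u_3\|^2=3\sum_i\|u_i\|^2-\sum_{i<j}\|u_i-u_j\|^2 ,
\]
which holds for any three vectors. Applied to $t_1(y),t_2(y),t_3(y)$, it gives $3\sum_i\|t_i(y)\|^2\le\|y\|^2+2r\le\mu r+3r$. Since $\|u_i\|=\|t_i(y)\|$, a second application gives
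\[
\|z\|^2\le\mu r+3r-\sum_{i<j}\|u_i-u_j\|^2 .
\]
If $z$ is not short, it follows that $\|u_1-u_i\|<2\sqrt r$ for $i=2,3$. As $\|y_i-3u_i\|\le2\sqrt r$ for every $i$, we then have $\|y_1-y_i\|\le10\sqrt r$ for $i=2,3$.

An integer vector of Euclidean norm at most $10\sqrt r$ has $\ell_1$-norm at most $10r$. The number of such vectors is therefore at most $2^r\binom{11r}{r}\le(22e)^r<60^r$. The orbit of $y$ has size at least $h/2^r$. So, given $y_1$, each of the two independent events $\|y_1-y_i\|\le10\sqrt r$ has probability at most $120^r/h$. This proves \eqref{eq:short}.

\smallskip\noindent\emph{Choosing the frames.}
Choose frames $\sigma^1,\dots,\sigma^{2s}$ independently and uniformly at random. For each $a$, let $e_a$ be the number of pairs $(a',y)$ with $a'\ne a$ and $y\in\cT$ for which $z(\sigma^a,\sigma^{a'},y)$ is not short. By \eqref{eq:short},
\[
\mathbb E[e_a]\le2s\cdot h\cdot120^{2r}/N\le4\,(0.6)^{2r}h\le\eta h/4 .
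\]
By Markov's inequality, $e_a\le\eta h/2$ with probability at least $1/2$. Hence for some outcome at least $s$ indices $a$ satisfy $e_a\le\eta h/2$. Keep $s$ of these frames, with their partitions and functions.

For a retained index $a$, the vectors $z(\sigma^a,\sigma^{a'},y)$ with $a'\ne a$ and $y\in\cT$ take at most $\eta h/4$ short values and at most $\eta h/2$ other values. By \eqref{eq:restrict}, this proves Item 2.
\end{proof}

We now use two copies of this structure, one for each of the two matrices being multiplied.

\begin{proof}[Proof of Lemma \ref{lem:scheme}]
Apply Lemma \ref{lem:code} with $\eta=\theta/4$, and let $\K=\mathbb Q(\zeta)$. For $v\in V$, let $j_a(v)$ be the index $j$ such that $v\in V_{a,j}$.

For $a\in[s]$, let $X^a$ and $B^a$ be $N\times N$ matrices of variables. In both, the rows are indexed by $[N]$ and the columns by $\cY^2$, which is a set of size $h^2=N$. We first compute the inner products
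\[
Z^a[i,j]=\sum_{l\in\cY^2}X^a[i,l]\,B^a[j,l],
\]
and then transpose the resulting identity. For $(v,w)\in V^2$, define the linear forms
\begin{align*}
F(v,w)&=\sum_{a\in[s]}\ \sum_{y,y'\in\cT}X^a[j_a(w),(y,y')]\,\frac{f_{a,y}(v)}{f_{a,y'}(w)},\\
G(v,w)&=\frac1{h^2}\sum_{a\in[s]}\ \sum_{y,y'\in\cT}B^a[j_a(v),(y,y')]\,\frac{f_{a,y'}(w)}{f_{a,y}(v)} .
\end{align*}

Fix $a,i,j$, and let $Q=Q_{a,i,j}=V_{a,j}\times V_{a,i}$. On $Q$, write $F=F_0+F_1$ and $G=G_0+G_1$, where $F_0$ and $G_0$ consist of the terms with index $a$. Then
\begin{equation}\label{eq:split}
\sum_QFG=\sum_QF_0G_0+\sum_QF_1G+\sum_QF_0G_1 .
\end{equation}
On $Q$ we have $j_a(w)=i$ and $j_a(v)=j$. Applying Item 1 of Lemma \ref{lem:code} to the sum over $v$ and to the sum over $w$, we get
\[
\sum_QF_0G_0=\sum_{l\in\cT^2}X^a[i,l]\,B^a[j,l].
\]
This is $Z^a[i,j]$ with at most $2\eta h^2$ of its terms missing.

Next consider $F_1$. For every value of the variables and every fixed $w$, the function $v\mapsto F_1(v,w)$ lies in $U_{a,j}$, by Item 2 of Lemma \ref{lem:code}. So $F_1$ lies in a fixed space of functions on $Q$, of dimension at most $\eta h\cdot h$. Expanding $F_1$ in a basis of this space expresses $\sum_QF_1G$ as a sum of at most $\eta h^2$ products, each of a linear form in the $X$-variables and a linear form in the $B$-variables. In the same way, $w\mapsto G_1(v,w)$ lies in $U_{a,i}$ for every fixed $v$, so $\sum_QF_0G_1$ is a sum of at most $\eta h^2$ such products. Substituting into \eqref{eq:split}, we obtain
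\begin{equation}\label{eq:identity}
Z^a[i,j]=\sum_{(v,w)\in Q_{a,i,j}}F(v,w)\,G(v,w)+\sum_{c}\phi_{a,i,j,c}\,\psi_{a,i,j,c}.
\end{equation}
Here the $\phi$'s are linear forms in the $X$-variables, the $\psi$'s are linear forms in the $B$-variables, and $c$ takes at most $4\eta h^2=\theta N$ values.

Finally, multiply \eqref{eq:identity} by a new variable $A^a[i,j]$, and sum over all $a,i,j$. This gives
\begin{align*}
\sum_{a,i,l}X^a[i,l]\,(A^aB^a)[i,l]
={}&\sum_{(v,w)\in V^2}F(v,w)\cdot\Big(\sum_{a}A^a[j_a(w),j_a(v)]\Big)\,G(v,w)\\
&+\sum_{a,i,j,c}\phi_{a,i,j,c}\cdot A^a[i,j]\,\psi_{a,i,j,c}.
\end{align*}
Comparing the coefficients of $X^a[i,l]$ shows that $(A^aB^a)[i,l]$ is a $\K$-linear combination of the multiplications
\[
\Big(\sum_{a'}A^{a'}[j_{a'}(w),j_{a'}(v)]\Big)\cdot G(v,w)
\qquad\text{and}\qquad
A^{a'}[i',j']\cdot\psi_{a',i',j',c}.
\]
We declare those of the first kind shared, and those of the second kind private. There are $|V|^2=N^3$ shared multiplications. The entry $A^a[i,j]$ appears in the one indexed by $(v,w)$ exactly when $(v,w)\in Q_{a,i,j}$, which happens $h^2=N$ times. The same entry is the left factor of at most $\theta N$ private multiplications. So we have an $(N,s,\theta)$-scheme, and the bounds on $N$ and $s$ are those of Lemma \ref{lem:code}.
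\end{proof}

\section{From Counting to Cycle Detection}\label{sec:detect}

\begin{proof}[Proof of Corollary \ref{cor:detect}]
Let $L$ be the length of the cycle that we seek. We treat an undirected edge as two opposite arcs. By derandomized color-coding \cite{AYZcolor}, one can construct in time $\tilde O(n)$ a family of $O(\log n)$ colorings of the vertices with $L$ colors, such that every set of $L$ vertices receives distinct colors in at least one of them. Compose each coloring with every permutation of the colors.

For a coloring in the resulting family, let $A_i$ be the $0/1$ matrix of the arcs that go from color $i$ to color $i+1$ modulo $L$. Then $\tr(A_1\cdots A_L)$ counts the directed cycles whose vertices are colored $1,\dots,L$ in this order. So the input has a cycle of length $L$ if and only if one of these traces is positive.

For (i), delete the isolated vertices, so that $n\le2m$, and apply Theorem \ref{thm:trace} with $L=k$. For (ii), apply Lemma \ref{lem:reduction} to the underlying undirected graph, and then apply Theorem \ref{thm:trace}.
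\end{proof}

\appendix
\section{Proof of Observation \ref{obs:ck}}

We recall the definition of $c_k$ from \cite[Section 5]{GLSY}. Let $M(x,y,z)$ be the exponent for multiplying an $n^x\times n^y$ matrix by an $n^y\times n^z$ matrix, so that $M(x,x,x)=\omega x$. Given $x_0,\dots,x_{k-1}\in[0,1]$, with indices taken cyclically, put $p_{i,i+1}=1$ and
\[
p_{i,j}=\min\Big\{p_{i,j-1}+x_{j-1},\ \ p_{i+1,j}+x_{i+1},\ \ \min_{i<u<j}\max\{p_{i,u},\,p_{u,j},\,M(1-x_i,1-x_u,1-x_j)\}\Big\}.
\]
Then $c_k$ is the maximum, over all choices of the $x_i$, of $\min_{i\ne j}\max\{p_{i,j},p_{j,i}\}$.

Let $\ell=\lceil k/2\rceil$, and take every $x_i$ to be $1/\ell$. The hypothesis on $\omega$ says exactly that $\omega(1-1/\ell)\ge2-1/\ell$. So the third option in the recurrence is always at least $2-1/\ell$. By induction on $\lambda$, if the arc from $i$ to $j$ has $\lambda$ edges, then
\[
p_{i,j}\ge\min\{1+(\lambda-1)/\ell,\ 2-1/\ell\}.
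\]
For any $i\ne j$, one of the two arcs between them has at least $\ell$ edges. Hence $c_k\ge2-1/\ell$, and so $d_k=2-1/\ell$.\qed

\end{document}
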